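\documentclass[11pt]{amsart}

\usepackage[a4paper,margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{esint}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\PV}{\operatorname{P.V.}}

\title[A half-space theorem for the Allen--Cahn equation]{A Half-Space Theorem for the Classical and Fractional Allen--Cahn Equations in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J61, 35R11, 35B06, 35B08, 35B53}
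\keywords{Allen--Cahn equation, half-space theorem, fractional Laplacian, moving planes, antisymmetric Harnack inequality}

\begin{document}

\begin{abstract}
We prove a half-space theorem for the Allen--Cahn equation
\[
(-\Delta)^su=u-u^3\quad\text{in }\R^n,\qquad n\ge2,\quad 0<s\le1:
\]
a nonconstant bounded solution whose interface lies on one side of a hyperplane is one-dimensional. No stability, monotonicity or energy bound is assumed. For $s=1$ this settles the case $n\ge4$, left open by Hamel, Liu, Sicbaldi, Wang and Wei. For $s<1$ the hyperplane may be replaced by a graph of small power growth. The main tool is a moving-plane estimate for approximate solutions, based on a weak Harnack inequality for shifted antisymmetric functions. By a separate argument, for $s=1$ we also allow the growth $\gamma\log|x'|$ with any $\gamma<1/\sqrt2$.
\end{abstract}
\maketitle

\section{Introduction}

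Many rigidity theorems for minimal surfaces have a counterpart for entire solutions of the Allen--Cahn equation. Reflection and sliding arguments, in the tradition of Alexandrov \cite{Alex62} and Gidas--Ni--Nirenberg \cite{GNN79}, are basic tools on both sides. The Gibbons conjecture, proved in \cite{BBG00,BHM00,Far99} and extended to the fractional Laplacian in \cite{FV11b}, states that a solution tending uniformly to $\pm1$ as $x_n\to\pm\infty$ is one-dimensional. For minimizers of the classical energy, information on one side suffices \cite{FV11a}. For general solutions, the one-sided question corresponds to the half-space theorem of Hoffman and Meeks \cite{HM90}: a connected, properly immersed minimal surface in a half-space of $\R^3$ is a plane. Hamel, Liu, Sicbaldi, Wang and Wei \cite{HLSWW21} proved the Allen--Cahn version for $n\le3$. For $n\ge4$ they showed that the solution lies on one side of a one-dimensional solution and approaches it along a sequence of translations, and they left its rigidity open. In these dimensions the statement for minimal hypersurfaces is false, because the catenoid lies in a slab.

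We prove that the Allen--Cahn half-space theorem holds in every dimension, for the Laplacian and for the fractional Laplacian. We know of no earlier result of this kind for general solutions when $n\ge4$ or $s<1$. The recent work \cite{Half26a,Half26b} on the Berestycki--Caffarelli--Nirenberg conjecture concerns a different problem, in which the solution vanishes on the bounding hyperplane. Here nothing is prescribed on that hyperplane or below it.

\subsection{The equation and the solution class}
Throughout, $n\ge2$, $0<s\le1$ and $x=(x',x_n)\in\R^{n-1}\times\R$. The operator $(-\Delta)^s$ has symbol $|\xi|^{2s}$. Thus, for $s<1$,
\[
(-\Delta)^su(x)=\PV\!\int_{\R^n}\bigl(u(x)-u(x+z)\bigr)K(z)\,dz,\qquad K(z):=c_{n,s}|z|^{-n-2s}.
\]
We study
\begin{equation}\label{eq:main}
(-\Delta)^su=f(u)\quad\text{in }\R^n,\qquad f(t):=t-t^3.
\end{equation}
A \emph{solution} is a function $u\in C^2(\R^n;[-1,1])$ satisfying \eqref{eq:main}. By interior regularity, $\|D^ku\|_\infty\le C(n,s,k)$ for every $k$. By the strong maximum principle, $|u|<1$ unless $u$ is constant.

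Let $g$ be the odd increasing solution on $\R$ with limits $\pm1$. Every increasing solution on $\R$ with these limits is a translate of $g$. For $s=1$ we have $g(t)=\tanh(t/\sqrt2)$, and for $s<1$,
\begin{equation}\label{eq:layer}
0<g'(t)\le C(1+|t|)^{-1-2s};
\end{equation}
see \cite{CS15,PSV13}. We call $\{|u|\le\theta\}$ the \emph{interface} of $u$, where $\theta$ is any fixed number such that
\begin{equation}\label{eq:theta}
\theta=0\quad\text{if }s=1,\qquad 0<\theta<1\quad\text{if }s<1.
\end{equation}

\begin{theorem}[Half-space theorem]\label{thm:main}
Let $n\ge2$ and $0<s\le1$. If $u$ is a nonconstant solution of \eqref{eq:main} and
\[
\{|u|\le\theta\}\subset\{x_n\le0\},
\]
then $u(x)=\pm g(x_n-t_0)$ for some $t_0\in\R$.
\end{theorem}

In the nonlocal case the interface may rise like a power of $|x'|$.

\begin{theorem}\label{thm:power}
Let $n\ge2$, $0<s<1$ and $\gamma=(n+5)^{-2}$. If $u$ is a nonconstant solution of \eqref{eq:main} and, for some $M>0$,
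\[
\{|u|\le\theta\}\subset\{x_n\le M(1+|x'|^\gamma)\},
\]
then $u(x)=\pm g(x_n-t_0)$ for some $t_0\in\R$.
\end{theorem}

\subsection{Moving planes with a defect}
Our starting point is an idea of Shen and Xie \cite{SX26}. If an equation holds only up to a defect, the reflected difference is nonnegative only after a constant $a$ is added. The resulting function satisfies
\begin{equation}\label{eq:shift}
v(x^\lambda)=2a-v(x),
\end{equation}
where $x^\lambda$ is the reflection of $x$. They observed that the shift contributes to $(-\Delta)^sv$ with a favorable sign. Hence $v$ obeys a weak Harnack inequality without a tail term, uniformly in $a$. They used this to prove a quantitative Gidas--Ni--Nirenberg theorem in a ball, building on the local theory of \cite{CCPP24} and the antisymmetric Harnack inequality of \cite{DTV23}.

We create such a defect on purpose. A shear of slope $\delta$ moves the interface into a half-space and changes the equation by $O(\delta)$. If the moving planes stop, the Harnack inequality makes the function almost even on a large region. Thus the upper phase reappears below the interface. We rule this out by sliding a bent copy of $g$. Letting $\delta\to0$ gives $\partial_nu>0$.

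It remains to identify the limit of $u$ as $x_n\to-\infty$, which could be a nonconstant stable solution in $\R^{n-1}$. For $s=1$ we exclude this by a blow-down. For $s<1$ we apply the same shift to a slightly tilted derivative of $u$. The known rigidity theorems for flat minimizers then complete the proof.

\subsection{Logarithmic growth}
For $s=1$, Modica's inequality gives a second route to Theorem~\ref{thm:main}, and a stronger statement.

\begin{theorem}\label{thm:log}
Let $n\ge2$, $s=1$ and $0\le\gamma<1/\sqrt2$. If $u$ is a nonconstant solution of \eqref{eq:main} and, for some $M>0$,
\[
\{u=0\}\subset\{x_n\le M+\gamma\log(1+|x'|)\},
\]
then $u(x)=\pm g(x_n-t_0)$ for some $t_0\in\R$.
\end{theorem}

The number $1/\sqrt2$ is the growth rate of the two-ended solutions constructed in \cite{ADW16} for $n\ge4$.

Section~2 contains the Harnack inequality, a maximum principle, the barriers and the blow-down results that we use. Theorems~\ref{thm:main} and~\ref{thm:power} are proved in Section~3. Section~4 gives two consequences, proves Theorem~\ref{thm:log} and discusses the admissible growth.

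\section{Preliminaries}

We write $\langle x'\rangle:=(1+|x'|^2)^{1/2}$ and $u_i:=\partial_iu$, and we denote balls of $\R^{n-1}$ by $B_r'$. The class $C_b^\infty$ consists of the functions on $\R^n$ that are bounded together with each of their derivatives. We fix $T$ with $g(T)=9/10$ and note that
\begin{equation}\label{eq:f}
|f'|\le2\quad\text{on }[-1,1],\qquad f'(t)\le-\tfrac13\quad\text{for }|t|\ge\tfrac23.
\end{equation}

\subsection{Weak Harnack inequality at a contact point}
For $\lambda\in\R$, set
\[
H_\lambda:=\{x_n>\lambda\},\qquad x^\lambda:=(x',2\lambda-x_n),\qquad w_\lambda(x):=w(x^\lambda).
\]
The next result adapts \cite[Theorem~2.1]{SX26} to an unbounded domain. We need it only at a zero of $v$, where it follows by folding the kernel as in \cite{CLL17}.

\begin{theorem}\label{thm:harnack}
Let $\Omega=\R^n$ or $\Omega=H_\lambda$, and let $a>0$. Suppose that $v\in C_b^\infty$ is nonnegative in $\Omega$ and vanishes at some $p\in\Omega$. If $\Omega=H_\lambda$, assume also \eqref{eq:shift}. Then $(-\Delta)^sv(p)\le0$. If, in addition,
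\begin{equation}\label{eq:ineq}
|(-\Delta)^sv|\le2v+3a\qquad\text{in }\Omega,
\end{equation}
then
\begin{equation}\label{eq:harnack}
\fint_{B_1(z)}v\,dx\le a\,\omega(|z-p|)\qquad\text{whenever }B_2(z)\subset\Omega.
\end{equation}
Here $\omega(r):=C_0(1+r)^{n+4}$ if $s<1$ and $\omega(r):=C_0\exp(C_0r)$ if $s=1$, with $C_0=C_0(n,s)\ge1$.
\end{theorem}

\begin{proof}
When $\Omega=H_\lambda$, put $d(x):=x_n-\lambda$.

\emph{Step I: the case $s<1$.} If $\Omega=\R^n$, both assertions follow from
\begin{equation}\label{eq:whole}
-(-\Delta)^sv(p)=\int_{\R^n}v(y)K(p-y)\,dy.
\end{equation}
If $\Omega=H_\lambda$, then \eqref{eq:shift} gives
\[
-(-\Delta)^sv(p)=\int_{H_\lambda}v(y)\bigl(K(p-y)-K(p-y^\lambda)\bigr)dy+2a\int_{H_\lambda}K(p-y^\lambda)\,dy.
\]
Since $|p-y^\lambda|^2=|p-y|^2+4d(p)d(y)$, both terms are nonnegative. Under \eqref{eq:ineq}, each is at most $3a$. The second equals $c\,a\,d(p)^{-2s}$, so $d(p)\ge c(n,s)>0$. Hence, for $d(y)\ge1$,
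\[
K(p-y)-K(p-y^\lambda)\ge c(1+|p-y|)^{-n-2s-2},
\]
and the bound on the first term gives \eqref{eq:harnack}.

\emph{Step II: the case $s=1$.} The first assertion is clear. Assume \eqref{eq:ineq} and let $\Omega=H_\lambda$. In $G:=\{v<a\}\cap\{0<d<1\}$ we have $|\Delta v|\le5a$. Thus $a-v-a(4d-3d^2)$ is bounded and subharmonic in $G$, and it is nonpositive on $\partial G$. The maximum principle in a slab gives $a-v\le4ad$ in $G$, so $d(p)\ge1/4$.

For either choice of $\Omega$, write $\Delta v=c(x)v+h(x)$ with $|c|\le2$ and $|h|\le3a$. The classical Harnack inequality, applied along a chain of balls of radius $1/16$ from $p$ to any point of $B_1(z)$, proves \eqref{eq:harnack}.
\end{proof}

\subsection{A maximum principle for approximate solutions}
For $\varepsilon>0$, an \emph{$\varepsilon$-solution} is a function $w\in C_b^\infty$ such that
\[
|w|\le1,\qquad|(-\Delta)^sw-f(w)|\le\varepsilon\quad\text{in }\R^n.
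\]
Any sequence of translates of $w$ has a subsequence converging in $C^\infty_{\rm loc}$, and the limit is again an $\varepsilon$-solution. The next argument is the usual first step of the sliding method \cite{BHM00}, with the defect included.

\begin{proposition}\label{prop:mp}
Let $w,\tilde w$ be $\varepsilon$-solutions. Let either $\Omega=\R^n$, or $\Omega=H_\lambda$ and $\tilde w=w_\lambda$. Suppose that
\[
a:=\sup_\Omega(\tilde w-w)>6\varepsilon.
\]
Then $v:=w-\tilde w+a$ satisfies \eqref{eq:ineq}, and every maximizing sequence eventually lies in
\[
\{w<\tfrac23\}\cap\{\tilde w>-\tfrac23\}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:f}, $|(-\Delta)^sv|\le2|v-a|+2\varepsilon\le2v+3a$ in $\Omega$.

Suppose that some maximizing sequence $x^{(k)}$ stays outside the stated set. Translate by $x^{(k)}$ and pass to a limit, keeping the same notation. In the half-space case, $x^{(k)}$ stays away from $\partial H_\lambda$, where $v=a$. Hence the limit domain is $\R^n$ or an open half-space containing $0$, and in the latter case \eqref{eq:shift} persists. Theorem~\ref{thm:harnack} gives $(-\Delta)^sv(0)\le0$. On the other hand, $w(0)$ and $\tilde w(0)=w(0)+a$ both lie in $[2/3,1]$ or both lie in $[-1,-2/3]$. Thus, by \eqref{eq:f},
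\[
(-\Delta)^sv(0)\ge f(w(0))-f(w(0)+a)-2\varepsilon\ge\frac a3-2\varepsilon>0,
\]
a contradiction.
\end{proof}

\subsection{Barriers}
The first lemma is a standard sweeping argument; compare \cite{BCN97}.

\begin{lemma}\label{lem:clear}
The only positive solution is $u\equiv1$. Moreover, for $\theta$ as in \eqref{eq:theta}, there is $R_0=R_0(n,s,\theta)$ such that a solution with $u>\theta$ in $B_{R_0}(x)$ satisfies $u(x)\ge9/10$.
\end{lemma}

\begin{proof}
Suppose that $u>0$ in $\overline{B_R(x)}$ and, if $s<1$, in all of $\R^n$. Let $\varphi$ be the first Dirichlet eigenfunction of $B_R(x)$, with $\varphi(x)=\max\varphi=1$ and eigenvalue $\mu R^{-2s}$. The quotient $u/\varphi$ attains its minimum at some $y\in B_R(x)$, and there $f(u(y))\le\mu R^{-2s}u(y)$. Hence
\[
u(x)^2\ge u(y)^2\ge1-\mu R^{-2s}.
\]
This proves the first assertion, and the second for $s=1$. If the second failed for $s<1$, compactness would give a solution with $u\ge\theta>0$ and $u(0)\le9/10$, contrary to the first.
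\end{proof}

\begin{lemma}\label{lem:shear}
There is $C_1=C_1(n,s)\ge1$ with the following property. If $u$ is a solution, $h\in\R$ and $0<|\delta|\le1/2$, then
$w(x):=u(x',x_n+h+\delta\langle x'\rangle)$
is a $C_1|\delta|$-solution.
\end{lemma}

\begin{proof}
Fix $x$. Put $X:=(x',x_n+h+\delta\langle x'\rangle)$ and $\psi(z'):=\delta(\langle x'+z'\rangle-\langle x'\rangle)$, so that $w(x+z)=u(X+z+\psi(z')e_n)$. The function $z\mapsto w(x+z)-u(X+z)$ has $C^2(B_1)$ norm at most $C|\delta|$. This settles the case $s=1$. For $s<1$, it shows that the contributions of $\{|z|<1\}$ to $(-\Delta)^sw(x)$ and $(-\Delta)^su(X)$ differ by at most $C|\delta|$.

On $\{|z|>1\}$ substitute $\zeta=z+\psi(z')e_n$. The Jacobian is $1$ and $\bigl||z|-|\zeta|\bigr|\le|\delta||\zeta|$. Hence the remaining contributions differ by at most
\[
\int_{\R^n}\bigl|K(z)\mathbf 1_{\{|z|>1\}}-K(\zeta)\mathbf 1_{\{|\zeta|>1\}}\bigr|\,d\zeta\le C|\delta|.\qedhere
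\]
\end{proof}

Fix a smooth nonincreasing function $\Phi$ on $[0,\infty)$, constant near $0$, with $\Phi(t)=4-t$ for $t\ge1$.

\begin{lemma}\label{lem:sphere}
Let $s<1$, $R\ge2$ and $y\in\R^n$. Then $b_y(x):=g\bigl(R\,\Phi(|x-y|/R)\bigr)$ is an $\varepsilon_R$-solution, where, with $C=C(n,s)$,
\[
\varepsilon_R:=CR^{-2s}\log R\quad\text{if }s\le\tfrac12,\qquad\varepsilon_R:=CR^{-1}\quad\text{if }s>\tfrac12.
\]
\end{lemma}

\begin{proof}
Write $b_y=g(\Psi)$, so that $|\nabla\Psi|\le C$ and $|D^2\Psi|\le C/R$. Fix $x$, and put $t:=\Psi(x)$, $\nu:=\nabla\Psi(x)$ and $Q(z):=|b_y(x+z)-g(t+\nu\cdot z)|$. Then
\begin{equation}\label{e:Q}
\bigl|(-\Delta)^sb_y(x)-|\nu|^{2s}f(b_y(x))\bigr|\le\int_{\R^n}QK\,dz.
\end{equation}
The regions $|z|\le1$ and $|z|\ge cR$ contribute $O(R^{-1}+R^{-2s})$, for any fixed $c>0$.

If $|x-y|\ge R$, then $|\nu|=1$. In $B_r$ we have $Q(z)\le g(t+\nu\cdot z+h)-g(t+\nu\cdot z-h)$ with $h=Cr^2/R$. Integration in the direction $\nu$ gives $\int_{B_r}Q\le Cr^{n+1}/R$. Summing over dyadic radii $1\le r\le R$ bounds \eqref{e:Q} by $\varepsilon_R$.

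If $|x-y|<R$, then $t\ge3R$. By \eqref{eq:layer}, $|f(b_y(x))|\le CR^{-2s}$, and $Q(z)\le CR^{-2-2s}|z|^2$ for $|z|\le cR$ with $c$ small. The same bound follows.
\end{proof}

\subsection{Blow-down limits}
We use the following known results.

\begin{proposition}\label{prop:known}
Let $u$ be a solution with $u_n>0$ and $u(x',x_n)\to\pm1$ as $x_n\to\pm\infty$ for every $x'$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u$ minimizes the energy under compactly supported perturbations \textup{\cite{AAC01,PSV13}}.
\item Every sequence $R_k\to\infty$ has a subsequence along which $u(R_k\,\cdot)\to\mathbf 1_E-\mathbf 1_{E^c}$ in $L^1_{\rm loc}$. The set $E$ locally minimizes the perimeter if $s\ge1/2$, and the $2s$-fractional perimeter if $s<1/2$. For each $\kappa<1$, the sets $\{|u(R_k\,\cdot)|\le\kappa\}$ converge locally uniformly to $\partial E$ \textup{\cite{CC95,Mod87,SV12,SV14}}.
\item Suppose that $\{|u|\le\kappa\}\cap B_R\subset\{|x_n|\le o(R)\}$ as $R\to\infty$, for each $\kappa<1$. Then $u$ is one-dimensional. See \textup{\cite{Sav09}} for $s=1$, \textup{\cite{Sav18,Sav19}} for $1/2\le s<1$ and \textup{\cite{DSV20}} for $s<1/2$.
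\end{enumerate}
\end{proposition}

For $s=1$, set $W(t):=(1-t^2)^2/4$ and
\[
\E:=\tfrac12|\nabla u|^2+W(u),\qquad\sigma:=\int_\R(g')^2\,dt,\qquad\Theta(r):=\frac1{\sigma|B_r'|}\int_{B_r}\E\,dx.
\]
By Modica \cite{Mod85,Mod89},
\begin{equation}\label{eq:modica}
|\nabla u|^2\le2W(u),
\end{equation}
and $\Theta$ is nondecreasing. We denote its limit at infinity by $\Theta_\infty$.

\begin{lemma}\label{lem:cone}
Let $s=1$ and let $u$ be a nonconstant solution with $\Theta_\infty<\infty$. Suppose that $u\ge9/10$ in $\{x_n\ge\psi(|x'|)\}$, where $\psi$ is continuous and $\psi(r)=o(r)$. Then $\Theta_\infty$ is a positive integer, and $\{|u|\le\kappa\}\cap B_R\subset\{|x_n|\le o(R)\}$ for each $\kappa<1$.
\end{lemma}

\begin{proof}
Let $R_k\to\infty$. By \cite[Theorem~1]{HT00}, along a subsequence the rescaled energy measures converge to $\sigma\|V\|$, where $V$ is a stationary integral $(n-1)$-varifold. Moreover, for $0<\kappa<1$ the sets $\{|u(R_k\,\cdot)|\le\kappa\}$ converge locally in the Hausdorff sense to $\supp V$. Hence $\supp V\subset\{x_n\le0\}$.

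The density ratio of $V$ at $0$ is constantly $\Theta_\infty>0$, so $V$ is a cone. Testing stationarity with $\varphi(|x|)e_n$ gives $\int\varphi'(|x|)\,x_n|x|^{-1}\,d\|V\|=0$ for every nonincreasing cutoff $\varphi$. Thus $\supp V\subset\{x_n=0\}$. By the constancy theorem, $V$ is an integer multiple of this hyperplane.
\end{proof}

\section{One-dimensional symmetry}

We begin with the quantitative moving-plane estimate.

\begin{proposition}\label{prop:planes}
For $D\ge1$ there is $\varepsilon_*=\varepsilon_*(n,s,D)>0$ with the following property. If $0<\varepsilon\le\varepsilon_*$ and $w$ is an $\varepsilon$-solution with $w\ge9/10$ in $\{x_n\ge0\}$, then
\[
w_\lambda\le w+7\varepsilon\quad\text{in }H_\lambda,\qquad\text{for every }\lambda\ge-D.
\]
If $s<1$, then $\varepsilon_*\ge c(n,s)D^{-(n+4)(n+5)}$.
\end{proposition}

\begin{proof}
Define
\[
h:=D+T+2,\qquad D_1:=3D+2T+2,\qquad\eta:=\frac1{70C_1\omega(D_1)},\qquad\varepsilon_*:=\frac1{70\,\omega(2D_1/\eta)}.
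\]
Then $\varepsilon_*\le C_1\eta$, and $\varepsilon_*$ has the stated size when $s<1$.

\emph{Step I: a contact point.} The function $a(\lambda):=\sup_{H_\lambda}(w_\lambda-w)$ is continuous, because $w$ is Lipschitz. If $a(\lambda)>6\varepsilon$, Proposition~\ref{prop:mp} places every maximizing sequence eventually in $\{\lambda<x_n<0\}$. In particular, $a(\lambda)\le6\varepsilon$ for $\lambda\ge0$.

Suppose that the conclusion fails. Then $a(\lambda)=7\varepsilon$ for some $\lambda\in[-D,0)$. We replace $w$ by a limit of its horizontal translates along a maximizing sequence. This preserves the hypotheses on $w$. Now $v:=w-w_\lambda+7\varepsilon$ is nonnegative in $H_\lambda$ and vanishes at a point $p=(0,p_n)$ with
\[
\lambda<p_n\le0,\qquad w(p)\le\tfrac23.
\]

\emph{Step II: the upper phase reappears below.} Let $z=(z',h)$ with $|z'|\le D_1/\eta$. Then $|z-p|\le2D_1/\eta$. Theorem~\ref{thm:harnack}, with $\Omega=H_\lambda$ and $a=7\varepsilon$, gives $\fint_{B_1(z)}v\le1/10$. Hence
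\begin{equation}\label{eq:below}
\fint_{B_1(z^\lambda)}w\,dx\ge\fint_{B_1(z)}(w-v)\,dx\ge\frac8{10}.
\end{equation}

\emph{Step III: sliding.} Put
\[
g_\tau(x):=g(x_n-\tau-\eta\langle x'\rangle),\qquad m(\tau):=\sup_{\R^n}(g_\tau-w).
\]
By Lemma~\ref{lem:shear}, $g_\tau$ and $w$ are both $C_1\eta$-solutions. If $m(\tau)>6C_1\eta$, Proposition~\ref{prop:mp} shows that the supremum is attained in the closure of the bounded set
\[
\{\tau-T+\eta\langle x'\rangle<x_n<0\}.
\]
This set is empty for $\tau=T$, so $m(T)\le6C_1\eta$. Evaluating at $p$, we also get
\[
m(-D-T-1)\ge\tfrac9{10}-\tfrac23>7C_1\eta.
\]
Thus $m(\tau)=7C_1\eta$ for some $\tau\in[-D-T-1,T]$. This value is attained at a point $q$ with $|q'|\le D_1/\eta$ and $-D_1\le q_n\le0$.

Take $z=(q',h)$. The last coordinate of $z^\lambda$ lies in $[-D_1,-h]$. Therefore $|z^\lambda-q|\le D_1$, and $g_\tau\le0$ in $B_1(z^\lambda)$. Theorem~\ref{thm:harnack}, now with $\Omega=\R^n$, yields
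\[
\fint_{B_1(z^\lambda)}w\,dx\le\fint_{B_1(z^\lambda)}(w-g_\tau+7C_1\eta)\,dx\le7C_1\eta\,\omega(D_1)=\frac1{10}.
\]
This contradicts \eqref{eq:below}.
\end{proof}

The density estimates for minimizers do not apply to our solutions at this stage, so we need a substitute. The counting of contact points below is modeled on the measure estimate of Savin \cite{Sav09}.

\begin{lemma}\label{lem:lower}
Let $s<1$, let $u$ be a solution with $u_n\ge0$, and let $R$ be large in terms of $n$ and $s$. Suppose that $u(p)\le2/3$ and that $u\ge9/10$ in $\{|x'-p'|\le6R,\ x_n\ge p_n+R\}$. Then
\[
\int_{B_{10R}(p)}u_n\,dx\ge c(n,s)R^{n-1}(\log R)^{-\frac{n-1}{2s}}.
\]
\end{lemma}

\begin{proof}
Assume that $p=0$. Put $a:=7\varepsilon_R$, and take $R$ so large that $a<1/30$ and $R\ge2T$. For $|y'|\le R$, we lower the barrier $b_y$ of Lemma~\ref{lem:sphere}. If $y_n=6R$, then $\{b_y>-2/3\}\subset\{u\ge9/10\}$, so $\sup(b_y-u)\le6\varepsilon_R$ by Proposition~\ref{prop:mp}. If $y_n=2R$, then $b_y(0)-u(0)\ge9/10-2/3>a$. Hence we can choose $y_n\in[2R,6R]$ with $\sup(b_y-u)=a$.

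By Proposition~\ref{prop:mp}, the function $v_y:=u-b_y+a\ge0$ vanishes at a point $q$ where $u\le2/3$ and $|b_y|\le7/10$. It follows that
\begin{equation}\label{eq:contact}
\bigl||q-y|-4R\bigr|\le T,\qquad|q'|\le\tfrac{11}2R,\qquad-3R\le q_n<R.
\end{equation}

\emph{Case $s\le1/2$.} One contact point suffices. By \eqref{eq:ineq} and \eqref{eq:whole}, $\fint_{B_r(q)}v_y\le Car^{2s}$. This is at most $1/40$ for $r:=cR(\log R)^{-1/(2s)}\le R/2$ with $c$ small. So $v_y\le1/10$ on at least three quarters of $B_r(q)$. Also $b_y\le7/10$ on the half of $B_r(q)$ where $(x-q)\cdot(q-y)\ge0$. Thus $u\le8/10$ on at least a quarter of $B_r(q)$. The vertical projection of this set has measure at least $cr^{n-1}$. On each corresponding vertical line, $u$ increases by at least $1/10$ before reaching the height $R$. This gives the estimate.

\emph{Case $s>1/2$.} Now $a=C/R$. Suppose that two centers $y,\tilde y$ have contact points $q,\tilde q$ with $|q-\tilde q|\le1$. Since $b_y-b_{\tilde y}=v_{\tilde y}-v_y$, Theorem~\ref{thm:harnack} gives $\fint_{B_1(q)}|b_y-b_{\tilde y}|\le C/R$. As $g'\ge c$ on $[-T-2,T+2]$, we obtain
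\[
\fint_{B_1(q)}\bigl||x-y|-|x-\tilde y|\bigr|\,dx\le\frac CR.
\]
In $B_1(q)$, the function $|x-y|-|x-\tilde y|$ differs from its linearization at $q$ by $O(1/R)$. Hence
\[
\left|\frac{q-y}{|q-y|}-\frac{q-\tilde y}{|q-\tilde y|}\right|\le\frac CR,
\]
and \eqref{eq:contact} gives $|y-\tilde y|\le C$. So a suitably separated set of $cR^{n-1}$ points $y'$ produces contact points at mutual distances greater than $1$. At each of them,
\[
u_n(q)=\partial_nb_y(q)=g'(4R-|q-y|)\,\frac{y_n-q_n}{|q-y|}\ge c.
\]
Since $u_n$ is nonnegative and uniformly Lipschitz, $\int_{B_{10R}}u_n\ge cR^{n-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:power}}
\begin{proof}[Proof of Theorem~\ref{thm:power}]
The region above the graph is connected. Replacing $u$ by $-u$ if necessary, we have $u>\theta$ there. By Lemma~\ref{lem:clear}, after increasing $M$,
\begin{equation}\label{eq:top}
u\ge\tfrac9{10}\quad\text{in }\{x_n\ge M(1+|x'|^\gamma)\}.
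\end{equation}

\emph{Step I: monotonicity.} For small $\delta>0$, put
\[
h_\delta:=\sup_{r\ge0}\bigl(M(1+r^\gamma)-\delta r\bigr)\le C\delta^{-\frac\gamma{1-\gamma}},\qquad w(x):=u(x',x_n+h_\delta+\delta\langle x'\rangle).
\]
Then $w$ is a $C_1\delta$-solution, and $w\ge9/10$ in $\{x_n\ge0\}$. Fix $x'$, $\mu\in\R$ and $t>0$. Let $D:=h_\delta+|\mu|+\langle x'\rangle$. Since
\[
\frac\gamma{1-\gamma}=\frac1{(n+4)(n+6)}<\frac1{(n+4)(n+5)},
\]
we have $C_1\delta\le\varepsilon_*(n,s,D)$ for small $\delta$. Proposition~\ref{prop:planes}, with $\lambda=\mu-h_\delta-\delta\langle x'\rangle$, gives
\[
u(x',\mu-t)\le u(x',\mu+t)+7C_1\delta.
\]
Letting $\delta\to0$, we get $u_n\ge0$. If $u_n\equiv0$, then $u\equiv1$ by \eqref{eq:top} and Lemma~\ref{lem:clear}. Hence $u_n>0$, by the strong maximum principle for $(-\Delta)^su_n=f'(u)u_n$.

The vertical translates of $u$ therefore converge in $C^\infty_{\rm loc}$ to solutions $u^\pm(x')$ as $x_n\to\pm\infty$. By Lemma~\ref{lem:clear}, $u^+\equiv1$.

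\emph{Step II: a tilted derivative.} Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For large $R$, set
\[
\phi(x):=\frac1R\,\chi\Bigl(\frac{|x'|}{R^2}\Bigr)\chi\Bigl(\frac{|x_n|}R\Bigr),\qquad\delta_R:=R^{-2-\min\{1,2s\}}\log R.
\]
Note that $|\partial_n\phi|\le CR^{-2}$ and $|\nabla_{x'}\phi|+|D^2\phi|\le CR^{-3}$. For $0\le\tau\le1$, define
\[
a(\tau):=\sup_{\R^n}(\tau\phi u_1-u_n)_+.
\]
Suppose that $a:=a(\tau)>0$. Then $v:=u_n-\tau\phi u_1+a\ge0$ vanishes at some $p\in\supp\phi$. In the integrals of this step, $u$, $v$, $\phi$ and the derivatives of $u$ are evaluated at $p+z$. Differentiating \eqref{eq:main}, we find
\begin{equation}\label{eq:IJ}
I:=\int_{\R^n}vK\,dz=af'(u(p))-\tau J,\qquad J:=\PV\!\int_{\R^n}\bigl(\phi-\phi(p)\bigr)u_1K\,dz.
\end{equation}
We claim that
\begin{equation}\label{eq:J}
|J|\le\tfrac12I+C_2\delta_R,\qquad C_2=C_2(n,s).
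\end{equation}

We use the following consequence of $|u|\le1$ and an integration by parts. If $k$ is smooth and bounded, and $|k(z)|+|z||\partial_1k(z)|\le\mu(|z|)$ for $|z|\ge1$, then
\begin{equation}\label{eq:parts}
\left|\int_{\{|z|>1\}}k\,u_1K\,dz\right|\le C\mu(1)+C\int_1^\infty\mu(t)\,t^{-2-2s}\,dt.
\end{equation}
Put $\zeta(z):=\chi(|z|/R)$ and write
\[
\phi(p+z)-\phi(p)=\zeta(z)\,\nabla\phi(p)\cdot z+r(z).
\]
The support of $\phi$ has diameter $O(R^2)$, so
\[
|r(z)|+|z||\partial_1r(z)|\le CR^{-1}\min\{1,|z|^2/R^2\}.
\]
By \eqref{eq:parts} and a direct estimate in $B_1$, the remainder $r$ contributes at most $C\delta_R$ to $|J|$.

The rest of $J$ equals $\sum_i\partial_i\phi(p)J_i$, where $J_i:=\PV\int\zeta z_iu_1K\,dz$. We have $|J_i|\le C$. Indeed, in $B_1$ the factor $z_iK$ is odd and $u_1$ is Lipschitz, and outside $B_1$ we use \eqref{eq:parts} with $\mu(t)=Ct$. Thus the terms with $i<n$ are $O(R^{-3})$.

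For $i=n$, observe that $z_nu_1-z_1u_n$ has mean zero on every sphere $\{|z|=t\}$. Moreover, $u_n=v-a+\tau\phi u_1$, and the constant $a$ drops out by oddness. Therefore
\[
J_n=\PV\!\int\zeta z_1u_nK\,dz=\int\zeta z_1vK\,dz+\tau\PV\!\int\zeta z_1\phi\,u_1K\,dz.
\]
The first integral is at most $2RI$ in absolute value, because $v\ge0$. The second is $O(1/R)$, by the argument used for $J_i$. Hence $|\partial_n\phi(p)J_n|\le CR^{-1}I+CR^{-3}$. This proves \eqref{eq:J} for large $R$.

\emph{Step III: the lower limit.} We show that, for large $R$,
\begin{equation}\label{eq:tilt}
u_n\ge\phi u_1-4C_2\delta_R\qquad\text{in }\R^n.
\end{equation}
The function $a(\tau)$ is continuous and $a(0)=0$. If \eqref{eq:tilt} fails, then $a(\tau)=4C_2\delta_R$ for some $\tau$. For this $\tau$, \eqref{eq:IJ} and \eqref{eq:J} give
\[
0\le\tfrac12I\le C_2\delta_R\bigl(4f'(u(p))+1\bigr).
\]
By \eqref{eq:f}, it follows that $|u(p)|<2/3$ and $I\le C\delta_R$.

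We have $|p'|\le2R^2$, $p_n\ge-2R$ and $\gamma<1/2$. So, by \eqref{eq:top}, Lemma~\ref{lem:lower} applies at $p$ with $3R$ in place of $R$. Let $\tilde\zeta(x):=\chi(|x-p|/(30R))$. Integrating by parts, we obtain
\[
CR^{n+2s}I\ge\int\tilde\zeta v\,dx\ge\int\tilde\zeta u_n\,dx-\int|\partial_1(\tilde\zeta\phi)|\,dx\ge cR^{n-1}(\log R)^{-\frac{n-1}{2s}}-CR^{n-2}.
\]
Since $1+2s<2+\min\{1,2s\}$, this contradicts $I\le C\delta_R$ for large $R$. Thus \eqref{eq:tilt} holds.

Suppose that $u^-$ is not constant. After a rotation in $x'$, we have $\partial_1u^-(\xi)>0$ at some $\xi\in\R^{n-1}$. Since $\phi(\xi,-R)=1/R$, \eqref{eq:tilt} gives $u_n(\xi,-R)\ge c/R$ for all large $R$. This is impossible, because $\int_\R u_n(\xi,t)\,dt\le2$. So $u^-$ is a constant zero of $f$. If $u^-\ge0$, then $u>0$ and $u\equiv1$. Hence $u^-\equiv-1$.

\emph{Step IV: flatness.} Proposition~\ref{prop:known} now applies. Let $E$ be any limit set as in part (ii). Then $0\in\partial E$, because $|u(0)|<1$, and $E\supset\{x_n>0\}$ by \eqref{eq:top}. We check that $E=\{x_n>0\}$.

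If $s<1/2$, the Euler--Lagrange inequality at a point with an interior tangent ball \cite[Theorem~5.1]{CRS10} gives $\PV\int(\mathbf 1_E-\mathbf 1_{E^c})K\,dx\le0$. So $E\cap\{x_n<0\}$ is a null set. If $s\ge1/2$, a tangent cone of $E$ at infinity is a minimizing cone containing $\{x_n>0\}$, so it is this half-space \cite[Theorem~15.5]{Giu84}. By the monotonicity formula, $E$ coincides with its tangent cone.

Thus every blow-down of $u$ has the interface $\{x_n=0\}$. By Proposition~\ref{prop:known}(ii) and (iii), $u$ is one-dimensional, necessarily in the direction $e_n$. It is increasing with limits $\pm1$, so $u(x)=g(x_n-t_0)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $s<1$, the result is contained in Theorem~\ref{thm:power}. Let $s=1$. Up to a change of sign, \eqref{eq:top} holds with $\gamma=0$. In Step~I above, $h_\delta$ and $D$ are then independent of $\delta$, so only the positivity of $\varepsilon_*$ is needed. Hence $u_n>0$ and $u^+\equiv1$.

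For a solution with these two properties, Ambrosio and Cabr\'e \cite{AC00} proved that $\int_{B_R}\E\le CR^{n-1}$. So Lemma~\ref{lem:cone} applies. If $u^-(\xi)>-1$ for some $\xi$, then the ray $\{\xi\}\times(-\infty,0]$ lies in $\{|u|\le\kappa\}$ for some $\kappa<1$, contrary to that lemma. Thus $u^-\equiv-1$, and Step~IV completes the proof.
\end{proof}

\section{Consequences, logarithmic growth, and sharpness}

\subsection{Two consequences}
The first says that one of the two limits in the Gibbons conjecture can be dropped.

\begin{corollary}
Let $0<s\le1$, and let $u$ be a solution with $u\to1$ as $x_n\to+\infty$, uniformly in $x'$. Then either $u\equiv1$ or $u(x)=g(x_n-t_0)$ for some $t_0\in\R$.
\end{corollary}

\begin{proof}
A vertical translate of the interface lies in $\{x_n\le0\}$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}
Let $s=1$. The closed convex hull of the zero set of a nonconstant solution is either a hyperplane or $\R^n$.
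\end{corollary}

\begin{proof}
A closed convex set other than $\R^n$ lies in a half-space. Apply Theorem~\ref{thm:main} after a rigid motion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:log}}
Let $s=1$. The stress tensor $S:=\E\,\mathrm{Id}-\nabla u\otimes\nabla u$ is divergence free. By \eqref{eq:modica},
\begin{equation}\label{eq:S}
0\le S\le\E\,\mathrm{Id},\qquad\operatorname{tr}S\ge(n-1)\E.
\end{equation}
The next lemma is a diffuse version of the mean value inequality of Michael and Simon \cite{MS73}.

\begin{lemma}\label{lem:mean}
If $\ell:\R\to[0,\infty)$ is convex, then $r\mapsto r^{1-n}\int_{B_r}\ell(x_n)\E\,dx$ is nondecreasing.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is smooth. Let $\varphi\ge0$ be smooth, nonincreasing, compactly supported and constant near $0$. Put $\Psi(x):=\int_{|x|}^\infty t\varphi(t)\,dt$. We test $\operatorname{div}S=0$ with $\ell(x_n)\varphi(|x|)x+\ell'(x_n)\Psi(x)e_n$. The two terms containing $\ell'$ cancel, and \eqref{eq:S} gives
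\[
0=\int\Bigl(\ell\varphi\operatorname{tr}S+\ell\varphi'\,\frac{Sx\cdot x}{|x|}+\ell''\Psi S_{nn}\Bigr)dx\ge\int\ell\,\E\bigl((n-1)\varphi+|x|\varphi'\bigr)dx.
\]
For $\varphi(t)=\varphi_0(t/r)$, this says that $r^{1-n}\int\ell\,\E\,\varphi_0(|x|/r)\,dx$ is nondecreasing. Let $\varphi_0\to\mathbf 1_{[0,1]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
We may assume that $u>0$ above the graph. Fix $\gamma<\alpha<\beta<1/\sqrt2$. For large $R$, set
\[
L:=\log R,\qquad\Lambda:=[-\beta L,\alpha L],\qquad\ell(t):=(t+\beta L)_+.
\]

\emph{Step I: an integral estimate.} If $|x'|\le2R$ and $x_n\ge\alpha L$, then $\dist(x,\{u=0\})\ge cx_n$. Where $u\ge9/10$, we have $\Delta(1-u)\ge1-u$. Hence Lemma~\ref{lem:clear}, the comparison principle and \eqref{eq:modica} give
\begin{equation}\label{eq:decay}
\E(x)\le C\exp(-cx_n)\qquad\text{for }|x'|\le2R,\ x_n\ge\alpha L.
\end{equation}
Let $\zeta:=\chi(|x'|/R)$, with $\chi$ as in Section~3.1. By \eqref{eq:decay}, we may test $\operatorname{div}S=0$ with $\ell(x_n)\zeta^2e_n$. Using \eqref{eq:S}, we get
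\[
\int_{\{x_n>-\beta L\}}\zeta^2S_{nn}\,dx\le2\int\ell\,\zeta\,|\nabla\zeta|\sqrt{\E S_{nn}}\,dx.
\]
Therefore
\begin{equation}\label{eq:cacc}
\int_{B_R'\times(-\beta L,\infty)}S_{nn}\,dx\le4\int\ell^2\E|\nabla\zeta|^2\,dx\le CL^3R^{n-3}.
\end{equation}

\emph{Step II: most vertical segments meet at most one layer.} Write $u=g(\rho)$. Then $|\nabla\rho|\le1$ by \eqref{eq:modica}, and $\Delta\rho=-\sqrt2\,u\,(1-|\nabla\rho|^2)$. Interior estimates give $|D^2\rho|\le C$. Moreover,
\[
S_{nn}\ge W(u)(1-\rho_n^2)\ge c\exp(-2\sqrt2|\rho|)(1-\rho_n^2).
\]
Let $Z$ be the set of $x'\in B_R'$ for which some $t\in\Lambda$ satisfies $\rho_n(x',t)=0$ and $|\rho(x',t)|\le\beta L$. For such $x'$ and $t$, we have $\int_t^{t+1}S_{nn}\,dx_n\ge cR^{-2\sqrt2\beta}$. Since $2\sqrt2\beta<2$, \eqref{eq:cacc} yields
\begin{equation}\label{eq:Z}
L|Z|\le CL^4R^{n-3+2\sqrt2\beta}=o(R^{n-1}).
\end{equation}

Let $x'\in B_R'\setminus Z$ and $b:=(\beta-\alpha)L/2$. Then $\rho(x',\cdot)$ takes each value of $(-b,b)$ at most once in $\Lambda$. Indeed, between two such points there would be a critical point, at which $|\rho|>\beta L$. As $|\rho_n|\le1$, their distance would exceed $2(\beta L-b)=|\Lambda|$. Consequently,
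\[
\int_\Lambda u_n^2\,dx_n\le\int_\Lambda g'(\rho)^2|\rho_n|\,dx_n\le\sigma+|\Lambda|\,g'(b)^2=\sigma+o(1).
\]
Since $\E=S_{nn}+u_n^2$ is bounded, this together with \eqref{eq:cacc} and \eqref{eq:Z} gives
\begin{equation}\label{eq:one}
\int_{B_R'\times\Lambda}\E\,dx\le(\sigma+o(1))|B_R'|.
\end{equation}

\emph{Step III: the density at infinity.} Fix $r>0$. By Lemma~\ref{lem:mean}, \eqref{eq:decay} and \eqref{eq:one},
\[
(\beta L-r)\,\Theta(r)\le\frac1{\sigma|B_R'|}\int_{B_R}\ell(x_n)\E\,dx\le(\alpha+\beta)L\,(1+o(1)).
\]
Letting $R\to\infty$ and then $r\to\infty$, we obtain $\Theta_\infty\le1+\alpha/\beta<2$. By Lemmas~\ref{lem:clear} and~\ref{lem:cone}, $\Theta_\infty=1$. A solution with $\Theta_\infty=1$ has the form $g(\nu\cdot x-t_0)$ with $|\nu|=1$, by a theorem of Wang \cite{Wang17}. The hypothesis on the zero set forces $\nu=\pm e_n$.
\end{proof}

\subsection{The admissible growth}
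For $n\ge4$, Agudelo, del Pino and Wei \cite{ADW16} constructed solutions whose zero set has two logarithmic ends. These ends are governed by a radial solution of the Liouville equation $\Delta h=c\exp(-2\sqrt2h)$ in $\R^{n-1}$, which grows like $\frac1{\sqrt2}\log|x'|$. So, for $n\ge4$, the constant $1/\sqrt2$ in Theorem~\ref{thm:log} cannot be increased. For axially symmetric two-ended solutions in $\R^3$, a nonexistence result for small logarithmic growth is proved in \cite{GLW17}.

\begin{remark}
Two questions remain for $s<1$. First, we do not expect the exponent $(n+5)^{-2}$ to be optimal, although the catenoidal solutions of \cite{CLW17} show that sublinear growth alone is not sufficient in general. Second, we have not treated the level $\theta=0$. The condition $\theta>0$ is used only to obtain \eqref{eq:top} from Lemma~\ref{lem:clear}.
\end{remark}

\end{document}
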